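\documentclass{article}
\usepackage{a4wide}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\err}{\operatorname{err}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title{Full rainbow matchings with a subpolynomial surplus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture of Aharoni and Berger says that $n$ matchings of size $n+1$ in a bipartite graph have a full rainbow matching. In the local form of this problem there may be any number of matchings, and their size is compared with the maximum degree $\Delta$ of their union. The R\"odl nibble gives positive results here, but it does not get past a surplus of about $\sqrt\Delta$ edges per colour.

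We prove that a properly edge-coloured simple graph of maximum degree $\Delta$ has a full rainbow matching whenever every colour has $\Delta+\Delta^{o(1)}$ edges. The graph need not be bipartite, and the number of vertices and colours is unrestricted. We also show that no constant surplus is enough for bipartite multigraphs: there are examples with $\Delta+\Omega(\log\log\Delta)$ edges of each colour and no full rainbow matching.

The proof improves an arbitrary matching by breaking it up at random and repairing it along short alternating chains.
\end{abstract}

\section{Introduction}
A transversal of a Latin square is a set of cells which uses every row, every column and every symbol exactly once. Some Latin squares have none, but a conjecture going back to Ryser, Brualdi and Stein \cite{Ryser,Brualdi,Stein} predicts that one can always come within one cell of a transversal. Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY} came within $O(\log n/\log\log n)$ cells for squares of order $n$, and Montgomery \cite{Montgomery} then reached $n-1$ cells for all large $n$.

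The cells containing a given symbol form a matching between rows and columns, so this is a question about coloured graphs. An edge-colouring is \emph{proper} if each colour class is a matching, and a \emph{full rainbow matching} is a matching with exactly one edge of every colour. Aharoni and Berger suggested that only the sizes of the colour classes should matter.

\begin{conjecture}[Aharoni and Berger, \cite{AB,ACH}]\label{ConjAB}
If a bipartite multigraph is properly coloured with $n$ colours, each having at least $n+1$ edges, then it has a full rainbow matching.
\end{conjecture}

Pokrovskiy proved that $n+o(n)$ edges of each colour are enough, first for simple graphs \cite{Pokrovskiy1} and then in general \cite{Pokrovskiy2}. Munh\'a Correia, Pokrovskiy and Sudakov \cite{CPS} reduced this to $n+O(n^{3/4})$.

A graph which is properly coloured with $n$ colours has maximum degree at most $n$. This suggests a much more general question, in which there may be any number of colours. \emph{If the maximum degree is $\Delta$, how many edges of each colour force a full rainbow matching?} We call the excess over $\Delta$ the \emph{surplus}. Aharoni and Berger \cite{AB} raised a question of this kind without requiring the colouring to be proper, and Gao, Ramadurai, Wanless and Wormald \cite{GRWW} found counterexamples to their conjectured answer. For proper colourings, Wdowinski \cite{Wdowinski} showed that a surplus of $1$ is not always enough. In the other direction, Delcourt and Postle \cite{DP} used the R\"odl nibble \cite{Rodl} to show that for simple graphs a surplus of $\Delta^{1-\alpha}$ suffices, for some $\alpha>0$.

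The nibble has a well-known limit. Adding to each edge its colour turns a properly coloured simple graph into a \emph{linear $3$-graph}, that is, a family of triples any two of which share at most one vertex. For these the benchmark is the following theorem.

\begin{theorem}[Alon, Kim and Spencer, \cite{AKS}]\label{ThmAKS}
Every $d$-regular linear $3$-graph has a matching which misses only an $O(d^{-1/2}\log^{3/2}d)$ proportion of the vertices.
\end{theorem}

The exponent $1/2$ corresponds to a surplus of $\sqrt\Delta$. It marks the point at which a typical uncovered vertex no longer lies in an edge of uncovered vertices. Kang, K\"uhn, Methuku and Osthus \cite{KKMO} improved the analogous exponent for every uniformity greater than $3$, but their method does not apply to triples. The recent nibble theorem of Gould and Kelly \cite{GK} also stops at $1/2$. Our main result lowers the exponent of the surplus from $1/2$ to $0$, while using every colour.

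\begin{theorem}\label{MainTheorem}
For every $\epsilon>0$ there is a $\Delta_0$ such that the following holds for $\Delta\geq\Delta_0$. Let $G$ be a properly edge-coloured simple graph of maximum degree at most $\Delta$, in which each colour has at least $\Delta+\Delta^{\epsilon}$ edges. Then $G$ has a full rainbow matching.
\end{theorem}

The special case of $\Delta$ colours sharpens the main theorem of \cite{Pokrovskiy1}: in any graph, $n$ edge-disjoint matchings of size $n+n^{o(1)}$ have a full rainbow matching. Another special case is list edge-colouring. Given a simple graph with a list $L(uv)$ on each edge, join $(u,x)$ to $(v,x)$ by an edge of colour $uv$ whenever $x\in L(uv)$. A full rainbow matching in the new graph is a proper colouring from the lists. So lists of size $\Delta+\Delta^{o(1)}$ suffice, where Molloy and Reed \cite{MR} needed $\Delta+O(\Delta^{1/2}\log^4\Delta)$.

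It is natural to hope that the true surplus is a constant, and that parallel edges make no difference, as in Conjecture~\ref{ConjAB}. Our second result shows that these two hopes cannot both be right.

\begin{theorem}\label{CubeTheorem}
For infinitely many $\Delta$ there is a properly edge-coloured $\Delta$-regular bipartite multigraph with no full rainbow matching, in which each colour has at least $\Delta+\frac14\log_2\log_2\Delta-2$ edges.
\end{theorem}

Neither theorem settles Conjecture~\ref{ConjAB}. We say more about this in Section~\ref{SectionConclusion}.

We now outline the proof of Theorem~\ref{MainTheorem}. Consider a matching in a $d$-regular linear $3$-graph whose free vertices have density $p$, where $1/d\ll p\ll d^{-1/2}$. There are few edges with three free vertices, but a typical free vertex still lies in $pd\gg1$ edges with two. Such an edge starts an alternating \emph{chain}, which covers some free vertices and frees three fewer. Augmenting along short alternating structures is familiar from \cite{Pokrovskiy1,KPSY,KKMO}. Frieze and Sorkin \cite{FS} passed the square root barrier in this way for random instances, reusing the vertices that they freed.

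In an arbitrary hypergraph we have to supply the randomness ourselves, and we ask for none from the matching. Instead we cover a small part of the free set by random edges, remove whatever is in the way, and remove some further edges at random. This creates more free vertices than it covers, but the new ones are uniformly distributed. A tree of bounded depth then combines separately chosen sets of them along chains, until almost all have gone. The net effect is to multiply $p$ by a constant less than $1$.

The obstacle to repeating this is that the free vertices may drift out of balance, with too many colours in one region and too many graph vertices in another. Imbalance is detected by functions whose sum over each edge is small. We show that, after smoothing, these functions have short local descriptions, so that the Local Lemma can control all of them at once. Linear programming duality then tells us how to choose the random edges. When $p$ reaches $d^{-1+o(1)}$, the remaining colours are covered by absorption \cite{RRS}, using the surplus as a reserve in the spirit of \cite{Kahn}.

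Section~\ref{SectionTools} contains the probabilistic lemmas. Theorem~\ref{MainTheorem} is proved in Section~\ref{SectionMain} and Theorem~\ref{CubeTheorem} in Section~\ref{SectionCube}. Section~\ref{SectionConclusion} discusses what remains open.

\section{Samples and chains in linear $3$-graphs}\label{SectionTools}
The following set-up is used throughout this section and the next. Fix $0<\eta\leq 1/6$, and let
$$t=\lceil 1/\eta\rceil,\qquad K=t+3,\qquad s=\lceil 16/\eta\rceil .$$
The constant $\gamma>0$ is sufficiently small in terms of $\eta$. The letter $C$ stands for constants which depend only on $\eta$, and may change from line to line. The constants in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$ may depend on $\gamma$ as well. We take $d$ sufficiently large, and put
$$\delta=d^{-1+\eta},\qquad \ell=\log^2 d .$$

Let $H$ be a $d$-regular linear $3$-graph on a set $V$ of $n\geq d^3$ vertices, where $3\mid n$. We identify $H$ with its set of edges. Two vertices are \emph{neighbours} if they lie in a common edge, and $N(v)$ is the set of $2d$ neighbours of $v$. For a function $a$ and a subset $S$ of its domain we write $a(S)=\sum_{x\in S}a(x)$. For a second function $f$ we write $a(f)=\sum_x a(x)f(x)$. Define an operator $B$ by
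$$(B\phi)(v)=\frac1d\sum_{u\in N(v)}\phi(u).$$
It is symmetric, its row sums are $2$, and $\|B\phi\|_\infty\leq\|\phi\|_1/d$.

It is convenient to fill out a matching with fictitious edges. A \emph{dummy} is a triple of vertices no two of which are neighbours. By the Hajnal--Szemer\'edi Theorem \cite{HS}, a graph on $3r$ vertices with maximum degree less than $r$ splits into $r$ independent triples. So any set of $3r\geq 6d+3$ vertices can be partitioned into dummies.

\begin{definition}
A \emph{state} $(M,T)$ consists of a set $T\subseteq V$ of \emph{free} vertices and a partition $M$ of $V\setminus T$ into \emph{blocks}, each of which is an edge of $H$ or a dummy. A \emph{cell} is a block or a free vertex.
\end{definition}

Since $H$ is linear, every edge outside $M$ meets three different cells. For the rest of this section we fix a state. Distances are measured in the graph which joins two vertices if they lie in a common edge or block. This graph has maximum degree at most $2d+2$.

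We will make random choices of \emph{objects}, such as vertices, edges, blocks and chains. Each object occupies $O(1)$ vertices at distance $O(1)$ from each other, and each vertex is occupied by $d^{O(1)}$ objects. The quantities that we need to control are described as follows.

\begin{definition}
A \emph{test} is a function $a$ from a family of objects to $[0,1]$, together with a positive integer $N_a$ called its \emph{cost}. Its \emph{range} is the set of vertices occupied by objects on which $a>0$. A family of tests is a \emph{system} if, for all $N$, each test of cost $N$ has a range of size at most $Nd^{O(1)}$, and each vertex is in the range of at most $d^{O(N)}$ tests of cost $N$.
\end{definition}

We write $\err(a)$ for any quantity which is $O(N_a\ell)$. Unless we say otherwise, a test has cost $1$, or inherits the cost of the test from which it is derived. Suppose that each test $a$ in a system is replaced by $d^{O(1)}$ tests of the same cost, with ranges within distance $O(1)$ of the range of $a$. The result is again a system. All the tests which we derive from others arise in this way, and we will not keep saying so. We also allow tests bounded by $O(1)$, since these can be rescaled.

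We use the following form of the Local Lemma \cite{AS,HSS}. Suppose that finitely many bad events are determined by independent variables, and write $A\sim A'$ if two distinct events share a variable. Suppose that there are $x_A\in(0,1)$ with $\mathbb P(A)\leq x_A\prod_{A'\sim A}(1-x_{A'})$ for each bad $A$. Then with positive probability no bad event occurs. Conditional on this, any event $E$ has probability at most $\mathbb P(E)\prod(1-x_A)^{-1}$, the product being over the bad events which share a variable with $E$.

\begin{lemma}\label{LocalLemma}
Suppose that objects carry independent variables, each with finitely many values. For each test $a$ in a system, suppose that there is a bad event of probability $\exp(-\Omega(N_a\ell))$, determined by the variables within distance $O(1)$ of the range of $a$. Then some outcome avoids all the bad events.
\end{lemma}
\begin{proof}
The probability space is finite, so we may assume that the system is finite. Let the probabilities be at most $e^{-2cN_a\ell}$, and put $x_a=e^{-cN_a\ell}$. Then
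$$\sum_{b\sim a}x_b\leq N_a d^{O(1)}\sum_{N\geq1}d^{O(N)}e^{-cN\ell}\leq N_a/2 .$$
Hence $\prod_{b\sim a}(1-x_b)\geq e^{-N_a}\geq x_a$, and the Local Lemma applies.
\end{proof}

Our first use of this is to split the cells into parts.

\begin{lemma}\label{LabelLemma}
Let $J=O(1)$. Suppose that each test $a$ in a system prescribes, for each object $X$, labels from $[J]$ for some $r_X\leq 3$ distinct cells met by $X$. Suppose that for each cell, the objects which prescribe a label for it have total $a$-value $O(1)$. Then the cells can be labelled so that, for each $a$, the objects whose prescriptions are satisfied have total $a$-value
$$(1\pm\gamma)\sum_X J^{-r_X}a(X)\pm\err(a).$$
\end{lemma}
\begin{proof}
Label the cells independently and uniformly, and let $Y$ be the total in question. Changing the label of a cell $z$ changes $Y$ by at most the total $a$-value $c_z$ of the objects which prescribe a label for $z$. We have $\sum c_z^2=O(\sum c_z)=O(\mathbb EY)$. McDiarmid's inequality \cite{McDiarmid} states that $\mathbb P(|Y-\mathbb EY|>y)\leq 2\exp(-2y^2/\sum c_z^2)$. For $y=\gamma\,\mathbb EY+N_a\ell$ this is $\exp(-\Omega(N_a\ell))$. Now apply Lemma~\ref{LocalLemma}.
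\end{proof}

Let $\xi_1,\xi_2,\dots$ be finitely many independent Bernoulli variables with means $q_i$, and let $c_i\in[-1,1]$ be determined by $\xi_1,\dots,\xi_{i-1}$. For $0<\kappa\leq1$ and $y>0$ we have
\begin{equation}\label{EqTail}
\mathbb P\Big(\Big|\sum c_i(\xi_i-q_i)\Big|>\kappa\sum|c_i|q_i+y\Big)\leq 2e^{-\kappa y}.
\end{equation}
Indeed, $e^x\leq 1+x+x^2$ for $|x|\leq1$, so the exponentials of the partial sums of $\pm\kappa c_i(\xi_i-q_i)-\kappa^2|c_i|q_i$ form supermartingales. The next lemma is a single bite of the nibble.

\begin{lemma}\label{BiteLemma}
Let $\cX$ be a family of objects, each of which \emph{claims} at most $2K$ of the blocks and vertices that it meets. Let $q_X\in[0,1]$ for $X\in\cX$, and suppose that the objects claiming any one block or vertex have total $q$-value at most $4\gamma$. Then for any system of tests on $\cX$ there is a family $\cA\subseteq\cX$, in which nothing is claimed twice, such that each test satisfies
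$$a(\cA)=(1\pm C\gamma)\,a(q)\pm\err(a).$$
\end{lemma}
\begin{proof}
Order $\cX$, and pick each $X$ independently with probability $q_X$. Call $X$ \emph{blocked} if it shares a claim with an earlier picked object, and let $\cA$ consist of the picked objects which are not blocked. Let $a'(Y)$ be the sum of $q_Xa(X)$ over the $X$ which share a claim with $Y$. Then $a'\leq 8K\gamma\leq1$ and $a'(q)\leq 8K\gamma\,a(q)$.

Apply \eqref{EqTail} with $\kappa=\gamma$ and $y=N_a\ell$, once with coefficients $a'(X)$ and once with coefficients $a(X)\one[X\text{ is not blocked}]$. By Lemma~\ref{LocalLemma}, some outcome avoids both deviations for every $a$. The first estimate shows that the sum of $q_Xa(X)$ over blocked $X$ is at most $16K\gamma\,a(q)+N_a\ell$. The second then gives the lemma.
\end{proof}

We will need to control $B^s\psi$ for \emph{every} function $\psi$. The next lemma reduces this to one system of tests. Its proof uses random sparsification, as in Maurey's empirical method \cite{Pisier}. We write $y^+=\max(y,0)$.

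\begin{lemma}\label{CodeLemma}
There is a system $\cB$ of tests, defined on the single vertices, edges and blocks, with the following property. For every $\psi:V\to\mathbb R$ there are $a_j\in\cB$ and $c_j>0$ such that
$$\sum_j c_jN_{a_j}\leq d^{-1+\eta/2}\|\psi\|_1\qquad\text{and}\qquad \sum_j c_ja_j(S)=(1+o(1))\big((B^s\psi)(S)\big)^+$$
for every vertex, edge or block $S$. The $o(1)$ is uniform.
\end{lemma}
\begin{proof}
Let $R=d^{1-\eta/4}$ and $\kappa=d^{-\eta/8}$. We begin with a rounding step.

\begin{claim}\label{ClaimRound}
If $\|f\|_\infty\leq b\leq u$, then there is a $g:V\to\{0,\pm1\}$ with $u\|g\|_1\leq2\|f\|_1$ and $\|B(f-ug)\|_\infty\leq 2\kappa b+u\ell/(\kappa d)$.
\end{claim}
\begin{proof}
Independently for each $v$, let $g(v)$ be the sign of $f(v)$ with probability $|f(v)|/u$, and $0$ otherwise. By \eqref{EqTail} with $y=\ell/\kappa$, the second inequality fails at a given vertex with probability at most $2e^{-\ell}$. Apply the Local Lemma with $x_A=e^{-\ell/2}$. Each variable is involved in $2d$ bad events, so conditioning on avoiding them at most doubles the probability that $g(v)\neq0$. Hence the conditional mean of $u\|g\|_1$ is at most $2\|f\|_1$.
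\end{proof}

A \emph{code} is a sequence $g=(g_1,\dots,g_s)$ of integer-valued functions on $V$. Its value, its cost and its test are
$$[g]=R\sum_{i=1}^sB^ig_i,\qquad N(g)=\sum_{i,v}\big\lceil\log_2(1+|g_i(v)|)\big\rceil,\qquad a_g(S)=\min\big(1,([g](S)-1)^+\big).$$
Join two vertices of $\bigcup_i\operatorname{supp}g_i$ if they are at distance at most $2s+1$, and call $g$ \emph{connected} if the resulting graph is connected. Let $\cB$ consist of the tests of the connected codes. A vertex lies in $d^{O(N)}$ such connected sets of size at most $N$, and each of these supports $2^{O(N)}$ codes of cost $N$. So $\cB$ is a system. Any code splits into connected codes whose costs add up to its cost. At most one of these contributes to any given $[g](S)$, so their tests add up to $a_g$.

Fix $\psi$, let $\tau$ be an integer power of $2$, and put $u=\tau R$. Replace by $0$ the values of $\psi$ with $|\psi(v)|<\tau/d$. Write the resulting function as $uh+f_0$, where $h$ is the integer-valued function obtained by rounding towards zero. Then $\|f_0\|_\infty\leq u$. For $i=0,\dots,s-1$ apply Claim~\ref{ClaimRound} to $f_i$ to obtain $h_i$, and put $f_{i+1}=B(f_i-uh_i)$. By induction
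$$\|f_i\|_\infty\leq(2\kappa)^iu+2\tau\ell\kappa\quad(i\geq1),\qquad \|f_i\|_1\leq 6^i\|f_0\|_1,$$
and in particular the claim applies at each step. Let $g^\tau$ be the code with value $R(B^sh+\sum_{i<s}B^{s-i}h_i)$. We have
$$\|B^s\psi-\tau[g^\tau]\|_\infty\leq 2^s\tau/d+\|f_s\|_\infty\leq\tau d^{-\eta/10},$$
$$N(g^\tau)=O\Big(\sum_{v:\,\tau/d\leq|\psi(v)|<u}\frac{|\psi(v)|}{u}+\sum_{v:\,|\psi(v)|\geq u}\log_2\frac{2|\psi(v)|}{u}\Big).$$
Multiply the last bound by $\tau$ and sum over $\tau$. A vertex $v$ appears in the first sum for $O(\log d)$ values of $\tau$, contributing $|\psi(v)|/R$ each time. Its contributions from the second sum add up to $O(|\psi(v)|/R)$. Hence $\sum_\tau\tau N(g^\tau)\leq d^{-1+\eta/2}\|\psi\|_1$.

Finally, let $y=(B^s\psi)(S)$, and note that $y^+=\sum_\tau\tau\min(1,(y/\tau-1)^+)$. The term indexed by $\tau$ differs from $\tau a_{g^\tau}(S)$ by at most $3\tau d^{-\eta/10}$, and both vanish when $\tau\geq2y^+$. So $\sum_\tau\tau a_{g^\tau}(S)=(1\pm12d^{-\eta/10})y^+$. Splitting each $g^\tau$ into connected codes completes the proof.
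\end{proof}

We use Lemma~\ref{CodeLemma} as follows. Suppose that an inequality between two non-negative linear combinations of the values $a(S)$ holds for every $a\in\cB$, up to $\err(a)$. Then it holds with $a(S)$ replaced by $\phi(S)^+$, or by $(-\phi(S))^+$, for every $\phi=B^s\psi$, up to a factor $1+o(1)$ and an additive error $o(\delta)\|\psi\|_1$. We refer to this as \emph{transferring} the inequality.

We now come to the alternating structures.

\begin{definition}
A \emph{chain} consists of distinct blocks $m_1,\dots,m_t$, two distinct vertices $v_j,u_j$ in each $m_j$, and distinct vertices $x_1,\dots,x_K$ outside these blocks, such that the following are edges of $H$:
$$e_1=\{x_1,x_2,v_1\},\qquad e_j=\{u_{j-1},x_{j+1},v_j\}\quad(2\leq j\leq t),\qquad e_{t+1}=\{u_t,x_{K-1},x_K\}.$$
We call $x_1,\dots,x_K$ its \emph{slots}.
\end{definition}

If the slots are free, then we can \emph{carry out} the chain by removing $m_1,\dots,m_t$ and adding $e_1,\dots,e_{t+1}$. This covers $K$ free vertices and frees the $K-3$ third vertices of the blocks.

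The slots will be filled from $K$ sets, chosen one after another. Let $0\leq\alpha\leq\beta$ be functions on $V$. A \emph{source with bounds $(\alpha,\beta)$} is a procedure which, given any system of tests on $V$, supplies a function $f:V\to[0,1]$ such that each test satisfies
$$a(\alpha)-\err(a)\leq a(f)\leq a(\beta)+\err(a).$$
Usually $f$ is the indicator of a set. A \emph{pin} is a condition of the form $x_j=v$ or $m_j=m$, and we only consider sets of pins which pin at most one block. Given a family $\cX$ of chains, a number $\theta$, and functions $f=(f_1,\dots,f_K)$, let
$$\Lambda_f(a,P)=\theta\sum_{X\in\cX\text{ satisfying }P}a(X)\prod_{j:\ x_j\text{ not pinned by }P}f_j(x_j).$$
We abbreviate $\Lambda_f(a,\emptyset)$ to $\Lambda_f(a)$, and $\Lambda_f(1,P)$ to $\Lambda_f(P)$.

\begin{lemma}\label{ChainLemma}
Let $\delta\leq p\leq1$ and $\theta=\Theta(d^{-(t+1)}p^{-(K-1)})$. For $j\in[K]$, suppose that we have a source with bounds $(\alpha_j,\beta_j)$, where $\beta_j=O(p)$. Then, given a system of tests on $\cX$, we can obtain $f_1,\dots,f_K$ from the sources so that the following hold.
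\begin{enumerate}[(i)]
\item $\Lambda_\alpha(a)-\err(a)\leq\Lambda_f(a)\leq\Lambda_\beta(a)+\err(a)$ for each test $a$.
\item $\Lambda_\alpha(P)-O(\ell^Kd^{-\eta})\leq\Lambda_f(P)\leq\Lambda_\beta(P)+O(\ell^Kd^{-\eta})$ for each $P\neq\emptyset$.
\item $\Lambda_\beta(P)$ is $O(p)$ if $P$ pins just a block, $O(1)$ if it pins just a slot, and $O(d^{-\eta})$ if $|P|\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first prove (iii). If $P$ pins $i$ slots and $Z$ chains satisfy $P$, then $\Lambda_\beta(P)=O(Zd^{-(t+1)}p^{1-i})$. We bound $Z$ by building a chain outwards from a pinned place. Passing through a block involves $O(1)$ choices. An edge can be chosen in $O(d)$ ways if one of its vertices is known, and in $O(1)$ ways if two are known. For $i\leq1$, this gives $Z=O(d^{t+1-i})$ if a block is pinned, and $Z=O(d^{t+1})$ if only a slot is pinned. These bounds are sufficient.

Now let $i\geq2$, and ignore any pinned block. Suppose that $r$ of the edges contain a pinned slot. Then $i-r$ is the number of end edges with both slots pinned. If $i=r$, start at a pinned slot, to get $Z=O(d^{t+2-r})$. If $i=r+1$, start at the fully pinned edge, to get $Z=O(d^{t+1-r})$. If $i=r+2<K$, then some middle edge has no pinned slot. Build from both ends towards it. It is then determined by two of its vertices, so $Z=O(d^{t-r})$. In all three cases $Z=O(d^{t+2-i})$, and so $\Lambda_\beta(P)=O((pd)^{1-i})=O(d^{-\eta})$. If $i=K$, then $Z=O(1)$ and $\Lambda_\beta(P)=O((pd)^{-(t+1)}p^{-1})=O(d^{-\eta})$, because $t\eta\geq1$.

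We choose $f_1,\dots,f_K$ in turn. Let $f^{j}=(f_1,\dots,f_j,\beta_{j+1},\dots,\beta_K)$, and suppose inductively that $\Lambda_{f^{j-1}}(P)\leq\Lambda_\beta(P)+O(\ell^{j-1}d^{-\eta})$ for all $P\ne\emptyset$. If $P$ pins $x_j$, then choosing $f_j$ has no effect on $\Lambda(a,P)$. Otherwise put $g(v)=\Lambda_{f^{j-1}}(a,P\cup\{x_j=v\})$. Then
$$\Lambda_{f^{j}}(a,P)=g(f_j)\qquad\text{and}\qquad\Lambda_{f^{j-1}}(a,P)=g(\beta_j).$$
By (iii) and the inductive hypothesis, $g=O(1)$ if $P=\emptyset$, and $g=O(\ell^{j-1}d^{-\eta})$ if $P\neq\emptyset$. Divide $g$ by this bound and submit it as a test to the $j$th source. We do this for $P=\emptyset$ and each given $a$, and also for $a=1$ and each $P\neq\emptyset$ which some chain satisfies. The upper bounds then increase by at most $\err(a)$ and $O(\ell^jd^{-\eta})$ respectively. For the lower bounds, also submit the functions $g$ formed with $\alpha_{j+1},\dots,\alpha_K$ in place of $\beta_{j+1},\dots,\beta_K$. These are no larger, so the same argument applies.
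\end{proof}

\section{Proof of Theorem~\ref{MainTheorem}}\label{SectionMain}
We first show how to thin out the free vertices in any regular linear $3$-graph. Colours will only appear towards the end of the section.

Given a state $(M,T)$ and a function $\phi$ on $V$, let
$$\|\phi\|_H=\frac1d\sum_{e\in H}|\phi(e)|,\qquad \|\phi\|_M=\sum_{m\in M}|\phi(m)|,\qquad\|\phi\|=\|\phi\|_H+\|\phi\|_M,$$
$$D\phi(v)=\frac1d\sum_{e\ni v}|\phi(e)|.$$
We have $\|\phi\|\leq2\|\phi\|_1$ and $D\phi(V)=3\|\phi\|_H$. Since $H$ is regular, we also have $|\phi(V)|\leq\|\phi\|_H$ and $|\phi+B\phi|\leq D\phi$.

The next definition is the invariant of our process. The first two conditions say that $T$ is spread out with density at most about $p$. The third says that $T$ is balanced: a function which nearly sums to zero on the edges and blocks also nearly sums to zero on $T$.

\begin{definition}
A state $(M,T)$ is \emph{$(p,\omega)$-good} if the following hold for every $v\in V$ and every $\psi:V\to\mathbb R$, where $\phi=B^s\psi$.
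\begin{enumerate}[(G1)]
\item $|N(v)\cap T|\leq pd$.
\item $D\phi(T)\leq p\|\phi\|_H+\omega\|\psi\|_1$.
\item $|\phi(T)|\leq p\|\phi\|+\omega\|\psi\|_1$.
\end{enumerate}
\end{definition}

We write $\Phi=p\|\phi\|+\omega\|\psi\|_1$ for the right-hand side of (G3). From now on $p_0$ is a positive constant which is sufficiently small in terms of $\eta$ and $\gamma$. In particular $p_0\leq\gamma$.

We will create random free vertices using three kinds of \emph{moves}.
\begin{itemize}
\item Add an edge $e\notin M$, and remove the blocks which meet it.
\item \emph{Discard} a vertex $v\notin T$, and remove its block.
\item Remove a block.
\end{itemize}
A move \emph{frees} the vertices of its removed blocks, other than those in the added edge and the discarded vertex. Discarded vertices will later be packed into dummies. For a move or chain $X$, let $\phi[X]$ be the sum of $\phi$ over the removed blocks, minus its sum over the added edges and the discarded vertex. This is the change that $X$ makes to the sum of $\phi$ over the free vertices. For a move $X$, let $|\phi|[X]$ be the sum of $|\phi(S)|$ over the same sets $S$.

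The following lemma gives a fractional plan which uses up $T$, frees all the other vertices at exactly the same rate, and discards very little.

\begin{lemma}\label{PlanLemma}
There is a constant $C_2$, depending only on $\eta$, with the following property. Let $(M,T)$ be $(p,\omega)$-good, where $\delta\leq p\leq p_0$ and $\delta\leq\omega\leq2\delta$. Then the moves have weights $\mu(X)\in[0,1]$ such that the following hold.
\begin{enumerate}[(i)]
\item Each move adding an edge has weight at most $C/d$. Each move discarding a vertex has weight between $\delta$ and $6\delta$.
\item Each vertex outside $T$ is freed with total weight exactly $C_2p$. Each block is removed with total weight between $C_2p$ and $2C_2p$. Each vertex of $T$ is covered with total weight $1\pm Cp$.
\item For every $\phi=B^s\psi$,
$$\sum_X\mu(X)\phi[X]=C_2p\,\phi(V)-\phi(T)\pm Cp\,\Phi\qquad\text{and}\qquad\sum_X\mu(X)|\phi|[X]\leq C\Phi .$$
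\end{enumerate}
\end{lemma}
\begin{proof}
Let $C_1=10\cdot2^s$. We claim that there are $y:H\to[-C_1p/d,C_1p/d]$ and $z:M\to[-C_1p,C_1p]$ such that
\begin{equation}\label{EqPrimal}
\Big|(B\one_T)(v)+\sum_{e\ni v}y(e)-\sum_{m\ni v}z(m)\Big|\leq\omega\qquad\text{for all }v\in V.
\end{equation}
The functions which could replace $B\one_T$ in this statement form a compact convex set, on which the maximum inner product with $\psi$ is $C_1p\|\psi\|+\omega\|\psi\|_1$. By separation, it is enough to show that $\langle\psi,B\one_T\rangle$ is at most this, for every $\psi$. Let $\chi_i=(-B)^i\psi$. Since $\|\psi+B\psi\|_1\leq3\|\psi\|_H$, telescoping gives $\|\chi_i-\psi\|_1\leq3\cdot2^i\|\psi\|_H$. By (G1) and (G3),
$$\langle\psi,B\one_T\rangle\leq|\chi_s(T)|+p\|\psi-\chi_{s-1}\|_1\leq p\|\chi_s\|+\omega\|\psi\|_1+3\cdot2^sp\|\psi\|_H .$$
As $\|\chi_s\|\leq\|\psi\|+6\cdot2^s\|\psi\|_H$, this proves \eqref{EqPrimal}.

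Give the move adding $e\notin M$ the weight $y(e)+(C_1p+|e\cap T|)/d$. Let $b(v)$ be the total weight of the moves adding an edge through $v$. If $v\in T$, then $b(v)=1+C_1p\pm\omega$. If $v\in m\in M$, then $b(v)\leq(2C_1+1)p$ and
$$b(v)=z(m)+C_1p\pm(\omega+2C_1p/d),$$
where the last term allows for $m$ being an edge. Put $\zeta(m)=\delta+\max_{v\in m}b(v)$ and $C_2=4C_1+4$. Give the move discarding $v\in m$ the weight $\zeta(m)-b(v)$. Give the move which only removes $m$ the weight $C_2p-2\zeta(m)\geq0$. Each vertex of $m$ is then freed with total weight $C_2p$, and $m$ is removed with total weight $C_2p+\zeta(m)$. This proves (i) and (ii).

For (iii), we have
$$\sum_X\mu(X)\phi[X]=C_2p\,\phi(V\setminus T)-(1+C_1p)\phi(T)\pm\omega\sum_{v\in T}|\phi(v)|.$$
Here $|\phi(T)|\leq\Phi$ by (G3), and $\sum_{v\in T}|\phi(v)|\leq p\|B^{s-1}\psi\|_1\leq Cp\|\psi\|_1$ by (G1). This gives the first estimate. The second sum is at most
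$$2C_1p\|\phi\|_H+D\phi(T)+6\delta\|\phi\|_1+2C_2p\|\phi\|_M,$$
which is at most $C\Phi$ by (G2).
\end{proof}

We can now prove the main step. It reduces $p$ by a constant factor without making $\omega$ any worse. For a state, we write $F$ for the set of vertices in dummies.

\begin{proposition}\label{StepProposition}
Let $(M,T)$ be $(p,\omega)$-good, where $\delta\leq p\leq p_0$ and $\delta\leq\omega\leq2\delta$, and let $c=\gamma/10$. Suppose that we are given a system of tests on $M$ and a system of tests on $H$. Then we can remove blocks, add edges and add dummies, to obtain a $((1-c)p,\omega)$-good state $(M',T')$ with the following properties.
\begin{enumerate}[(P1)]
\item For each given test $a$ on $M$, the removed blocks have total $a$-value $O(p)\,a(M)+\err(a)$.
\item For each given test $a$ on $H$, the added edges have total $a$-value $O(1/d)\,a(H)+\err(a)$.
\item $|N(v)\cap F'|\leq(1-cp)|N(v)\cap F|+O(\delta d)$ for every $v$.
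\end{enumerate}
\end{proposition}
\begin{proof}
Take $\mu$ from Lemma~\ref{PlanLemma} and $\cB$ from Lemma~\ref{CodeLemma}. Let $\rho=1/(200C_2)$, and let $h$ be the least integer with $(1-3\gamma/K)^h\leq\rho$. Note that $\gamma h\leq C$. Take the complete $K$-ary tree of height $h$. Let $J$ be its number of nodes, and let $\lambda=K^h/J\geq1/2$ be the proportion of them which are leaves. We will make moves at the leaves and carry out chains at the other nodes. A node of height $j$ will leave free vertices of total density about $Q_j$, measured relative to its parts, where
$$Q_j=(K-3\gamma)^j\gamma C_2p .$$
We have $Q_j=\Theta(p)$ and $Q_h/J\leq\rho\gamma C_2p=\gamma p/200$.

Let $\cV$ be the system of tests on $V$ consisting of $\one_{N(v)}$ for $v\in V$, and $v\mapsto\frac1d\sum_{e\ni v}a(e)$ for $a\in\cB$. Let $\cW$ be the system of tests on moves which record the following:
\begin{itemize}
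\item for $a$ in $\cB$ or in a given system, the $a$-value of the added edge, of the discarded vertex, and of the removed blocks, each separately and where defined;
\item for $a\in\cV$, the $a$-value of the vertices of $T$ which are covered;
\item for $v\in V$, the number of vertices of $N(v)$ which are discarded, and the number of vertices of $N(v)\cap F$ in removed blocks.
\end{itemize}

We label the cells with the nodes of the tree. Let $U_i$ be the union of the blocks with label $i$. A move \emph{belongs} to $i$ if all the cells that it involves have label $i$. In that case put $q_X=\gamma J^2\mu(X)$ if $X$ adds an edge, and $q_X=\gamma\mu(X)$ otherwise. Let $H_0$ be the set of edges outside $M$ which avoid $T$, and let $d_0=2d/J^2$. By Lemma~\ref{LabelLemma} we can choose the labels so that the following hold, for all nodes $i,j,k$.
\begin{enumerate}[(L1)]
\item Each $v\notin T$ lies in $(1\pm3\gamma)d_0$ edges $\{v,x,y\}\in H_0$, counted as ordered pairs $(x,y)\in U_i\times U_j$.
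\item The moves belonging to $i$ free each vertex of $U_i$ with total $q$-value $(1\pm2\gamma)Q_0$. They involve each cell with total $q$-value at most $2\gamma$.
\item For $b\in\cW$, the sum of $q_Xb(X)$ over the moves belonging to $i$ is $(1\pm\gamma)\frac\gamma J\,b(\mu)\pm\err(b)$.
\item For $a\in\cB$, the sum of $a(e)/d$ over the ordered edges of $H_0$ in $U_i\times U_j\times U_k$ is $(1\pm\gamma)\frac{6a(H_0)}{J^3d}\pm\err(a)$. The blocks in $U_i$ have total $a$-value $(1\pm\gamma)a(M)/J\pm\err(a)$.
\item For $a\in\cV$ we have $a(U_i)\leq2a(V)/J+\err(a)$.
\end{enumerate}
For (L1) we use the edges of $H_0$ at $v$, of which there are at least $(1-p)d-1$ by (G1), and prescribe labels for their other two cells. For (L2) we fix a cell, and use the test $d\mu(X)=O(1)$ on the relevant moves which add an edge at that cell, again prescribing labels for the other two cells. By linearity, any other cell is involved in $O(1)$ of these moves. The resulting error is $O(\ell/d)=o(p)$. For (L3) we use the test $\mu b$, whose total at each cell is $O(1)$ by Lemma~\ref{PlanLemma}(ii). The last two properties are immediate.

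The moves and chains chosen at each node will satisfy the following.
\begin{enumerate}[(F1)]
\item At a leaf, the family $\cA$ of chosen moves has $b(\cA)=(1\pm C\gamma)\frac\gamma J\,b(\mu)\pm\err(b)$ for $b\in\cW$.
\item At a node of height $j+1$, the bounds in (P1) and (P2) hold. Moreover, for $a\in\cB$ the added edges and the removed blocks have total $a$-values
$$(1\pm C\gamma)(t+1)\frac{3\gamma Q_j}{J}\cdot\frac{a(H_0)}d\pm\err(a)\qquad\text{and}\qquad(1\pm C\gamma)\,t\,\frac{3\gamma Q_j}{J}\,a(M)\pm\err(a).$$
\end{enumerate}
If a function $\alpha$ is constant on each $U_i$, let $|\alpha|$ denote the sum of these $J$ constants.

\begin{claim}\label{ClaimTree}
There are $\nu_0,\dots,\nu_h\leq C\gamma$ such that each node $i$, of height $j$, has a source of the following kind. It makes moves and carries out chains at the nodes of the subtree of $i$, satisfying (F1) and (F2) and involving only cells whose labels are in that subtree. It supplies the set of vertices which these free and do not cover again. Its bounds $(\alpha,\beta)$ are constant on each $U_k$, vanish outside the parts $U_k$ of the subtree, and satisfy $(1-\nu_j)Q_j\leq|\alpha|\leq|\beta|\leq(1+\nu_j)Q_j$.
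\end{claim}
\begin{proof}
Suppose that we are given a system of tests on $V$. If $i$ is a leaf, apply Lemma~\ref{BiteLemma} to the moves belonging to $i$, each claiming the cells that it involves. Use the tests in $\cW$, and for each given test $a$ the $a$-value of the freed vertices. By (L3) we get (F1). By (L2) we get a source with bounds $(1\mp C\gamma)Q_0\one_{U_i}$.

Now let $i$ have height $j+1$, and write $Q=Q_j$ and $\nu=\nu_j$. Its children provide sources with bounds $(\alpha_k,\beta_k)$ for $k\in[K]$. Let $\cX$ be the family of chains whose blocks lie in $U_i$, and whose slot $x_k$ lies in one of the parts of the $k$th child's subtree, for each $k$. Put
$$Z_0=2^td_0^{\,t+1},\qquad\theta=\gamma/(Z_0Q^{K-1}).$$
Prescribe the label of every slot. We count chains outwards from a given place using (L1). There are two ways to pass through each block, and keeping the blocks distinct excludes only $O(1)$ edges at each step. Up to a factor $1\pm C\gamma$, and provided that the labels agree, the number of chains is
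\begin{itemize}
\item $Z_0$ if a slot is given, or if the third vertex of some $m_k$ is given;
\item $3Z_0$ if some $m_k$ is given;
\item $Z_0/d_0$ if some $e_k\in H_0$ is given, with its vertices in order.
\end{itemize}
Apply Lemma~\ref{ChainLemma}, and let $S_1,\dots,S_K$ be the sets supplied by the children. The children involve different cells, so they do not interfere with each other or with $U_i$. Give the value $q_X=\theta$ to each chain in $\cX$ with $x_k\in S_k$ for all $k$, and let it claim its slots and its blocks. By Lemma~\ref{ChainLemma}(ii) and the counts above, a vertex is claimed with total $q$-value at most $2\gamma$. By (ii) and (iii), a block is claimed with total $q$-value $O(p)+o(1)\leq\gamma$. So Lemma~\ref{BiteLemma} gives a family $\cA$ of disjoint chains, which we carry out. Giving the same tests to both lemmas, we obtain
\begin{equation}\label{EqNode}
(1-C\gamma)\Lambda_\alpha(b)-\err(b)\leq b(\cA)\leq(1+C\gamma)\Lambda_\beta(b)+\err(b)
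\end{equation}
for every $b$ in any system of tests on chains that we choose in advance.

For each given test $a$ on $V$, we apply \eqref{EqNode} to the $a$-values of the slots and of the third vertices of the blocks. We also pass $a$ on to the children. Let $\nu'=C(\nu+\gamma)$ for a suitable $C$. Summing the counts over the labels of the slots, we find that up to $\err(a)$ the vertices covered in $S_k$ have $a$-value between $\gamma(1-\nu')a(\alpha_k)$ and $\gamma(1+\nu')a(\beta_k)$. Similarly, the newly freed vertices have $a$-value $(1\pm\nu')t\gamma Q\,a(U_i)$. So we have a source with bounds
\begin{align*}
\alpha&=\sum_k\big(\alpha_k-\gamma(1+\nu')\beta_k\big)^++(1-\nu')t\gamma Q\one_{U_i},\\
\beta&=\sum_k\big(\beta_k-\gamma(1-\nu')\alpha_k\big)+(1+\nu')t\gamma Q\one_{U_i}.
\end{align*}
To justify the positive parts, include among the given tests the restriction of each $a$ to the support of $\alpha$, which does not depend on the tests. Since $K-\gamma K+\gamma t=K-3\gamma$, these bounds satisfy the claim with $\nu_{j+1}=\nu_j+C\gamma(\nu_j+\gamma)$. Thus $\nu_j+\gamma\leq e^{C\gamma h}(\nu_0+\gamma)\leq C\gamma$ for all $j\leq h$, as required.

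It remains to check (F2), for which we apply \eqref{EqNode} to the tests $a(e_k)$ and $a(m_k)$. For $a\in\cB$, the counts and (L4) show that these have totals
$$\theta Q^K\cdot\frac{Z_0}{d_0}\cdot\frac{6a(H_0)}{J^3}=\frac{3\gamma Q}{J}\cdot\frac{a(H_0)}d\qquad\text{and}\qquad\theta Q^K\cdot3Z_0\cdot\frac{a(M)}J=\frac{3\gamma Q}{J}\,a(M),$$
up to a factor $1\pm C\gamma$ and an error $\err(a)$. For the tests in (P1) and (P2) it is enough to note that a block lies in $O(d^{t+1})$ chains and an edge in $O(d^t)$ chains.
\end{proof}

Apply the claim to the root, with the system $\cV$. Let $T''$ be the resulting set of free vertices, and $Z$ the set of discarded vertices. Properties (P1) and (P2) follow from (F1), (F2) and Lemma~\ref{PlanLemma}.

\emph{Dummies.} By (F1) and Lemma~\ref{PlanLemma}(i), each vertex has $\Theta(\delta d)$ neighbours in $Z$. In particular $|Z|\geq n/(2d)\geq 6d+5$. Move at most two vertices from $Z$ to $T''$, so that $3\mid|Z|$, and partition $Z$ into dummies. This defines $(M',T')$. By (F1) and Lemma~\ref{PlanLemma}(ii), the blocks removed at the leaves contain at least $cp|N(v)\cap F|-O(\ell)$ vertices of $N(v)\cap F$. This gives (P3).

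The two extra free vertices change $|N(v)\cap T''|$ by $o(pd)$. Since $\|\phi\|_\infty\leq2^s\|\psi\|_1/d$, they change $\phi(T'')$ and $D\phi(T'')$ by $o(\delta)\|\psi\|_1$. So we may work with $T''$ below.

\emph{Conditions (G1) and (G2).} Let $a\in\cV$. By (F1), the vertices of $T$ covered at the leaves have $a$-value at least $\gamma a(T)/4-\err(a)$. By (L5), the set supplied by the root has $a$-value at most $4(Q_h/J)a(V)+\err(a)$. Hence
$$a(T'')\leq(1-\gamma/4)a(T)+\gamma p\,a(V)/50+\err(a).$$
Taking $a=\one_{N(v)}$ gives (G1) with $(1-c)p$ in place of $p$, as $\ell=o(pd)$. Transferring the inequality for the other tests in $\cV$ gives
$$D\phi(T'')\leq(1-\gamma/4+o(1))D\phi(T)+(3\gamma/50+o(1))p\|\phi\|_H+o(\delta)\|\psi\|_1 .$$
Together with (G2) for $T$, this gives (G2) for $T'$.

\emph{Condition (G3).} The difference $\phi(T'')-\phi(T)$ is the sum of $\phi[X]$ over all the chosen moves and chains. Transfer (F1), and use Lemma~\ref{PlanLemma}(iii) and $p\leq\gamma$. We find that the leaves contribute
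$$\gamma\lambda\big(C_2p\,\phi(V)-\phi(T)\big)\pm C\gamma^2\Phi\pm o(\delta)\|\psi\|_1 .$$
For the other nodes, note that
$$\sum_{m\in M}\phi(m)=\phi(V)\pm\Phi,\qquad\frac1d\sum_{e\in H_0}\phi(e)=\phi(V)\pm\big(D\phi(T)+\|\phi\|_M/d\big)=\phi(V)\pm2\Phi .$$
Transferring (F2) now shows that a node of height $j+1$ contributes
$$\frac{3\gamma Q_j}{J}\Big(-\phi(V)\pm C\big(\gamma\|\phi\|+\Phi\big)\Big)\pm o(\delta)\|\psi\|_1 .$$
As $3\gamma Q_j=KQ_j-Q_{j+1}$, the coefficients $3\gamma Q_j/J$ telescope to $\gamma\lambda C_2p-Q_h/J$. So the main terms involving $\phi(V)$ almost cancel. Using $p\|\phi\|\leq\Phi$, $p\leq\gamma$ and $\delta\|\psi\|_1\leq\Phi$, we obtain
$$\phi(T'')=(1-\gamma\lambda)\phi(T)+\frac{Q_h}J\,\phi(V)\pm(C\gamma^2+o(1))\Phi .$$
Now $|\phi(T)|\leq\Phi$, and the second term is at most $\gamma p\|\phi\|_H/200\leq\gamma\Phi/200$ in absolute value. Hence $|\phi(T')|\leq(1-\gamma/4)\Phi$.

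Finally, (F1) and (F2) show that the bound in (P1) holds for $a\in\cB$. Transferring it gives $\|\phi\|_{M'}\geq(1-O(p))\|\phi\|_M-o(\delta)\|\psi\|_1$. Since $p\leq p_0$, this gives (G3) for $(M',T')$, with $(1-c)p$ in place of $p$.
\end{proof}

We now bring in the colours. Call $H$ \emph{$\sigma$-coloured} if its vertices are divided into \emph{colours}, \emph{points} and \emph{auxiliary} vertices, so that the following hold. Each edge is either \emph{coloured}, consisting of a colour and two points, or \emph{spare}, consisting of a point and two auxiliary vertices. Each point lies in exactly $\sigma$ spare edges.

\begin{lemma}\label{RegularLemma}
Let $G$ be a properly edge-coloured simple graph of maximum degree at most $\Delta$, in which each colour has exactly $d=\Delta+\sigma$ edges. Then there is a $\sigma$-coloured $d$-regular linear $3$-graph $H$, on $n\geq d^3$ vertices with $3\mid n$, such that $G$ has a full rainbow matching if $H$ has a matching covering all its colours.
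\end{lemma}
\begin{proof}
Start with the triples formed by an edge of $G$ and its colour. If some points have degree less than $\Delta$, take $2d$ disjoint copies of the hypergraph. For each such point $v$, add a new colour whose $d$ edges pair up the copies of $v$. Repeat this until all points have degree $\Delta$.

Next take $d^2$ disjoint copies, indexed by $(i,j)\in[d]^2$. For each point $v$, add auxiliary vertices $y_1,\dots,y_d,z_1,\dots,z_d$ and the edges $\{v_{ij},y_i,z_j\}$. Do this $\sigma$ times, and then take $3d^3$ disjoint copies. The result is linear and $d$-regular. The colours in any one copy of $G$ have received no new edges, so a matching which covers them gives a full rainbow matching of $G$.
\end{proof}

The next lemma builds the absorber. It plants some random spare edges, whose points can later be taken at no cost.

\begin{lemma}\label{AbsorberLemma}
Let $H$ be $\sigma$-coloured, where $\sigma\geq d^{2\eta}$, and let $0<q\leq p_0$ be a constant. Let $(M,T)$ be $(q,\delta)$-good, and suppose that each colour has at most $d/2$ neighbours outside the coloured edges of $M$. Then there is a $(Cq,2\delta)$-good state $(M',T')$ with no new dummies, and a non-empty family $\cX_u$ of chains for each colour $u$, such that the following hold.
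\begin{enumerate}[({A}1)]
\item Each chain in $\cX_u$ has $x_1=u$. Each of its blocks $m_j$ is a coloured edge of $M'$ whose colour is $u_j$. The slots $x_2,\dots,x_K$ are points in distinct spare edges of $M'$. We say that the chain \emph{uses} these $2t+2$ edges of $M'$.
\item If $a_u(m)$ is the proportion of $\cX_u$ which uses $m$, then $a_u(m)\leq d^{-\eta/2}$ and $\sum_ua_u(m)=O(d/(q\sigma))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Label the cells with $[K]$, and let $V_j$ be the union of the cells with label $j$. By Lemma~\ref{LabelLemma} we can arrange the following, for all $i,j\in[K]$.
\begin{itemize}
\item Each colour $u$ lies in at least $d/(2K^2)$ edges $\{u,x,v\}$ with $x\in V_i$, $v\in V_j$, and $v$ in a coloured edge of $M$.
\item Each point in $V_j$ lies in at least $\sigma/(2K^2)$ spare edges inside $V_j$ which are not in $M$.
\end{itemize}
For $2\leq j\leq K$, consider the moves which add a spare edge inside $V_j$. Give each the value $q_X=q/d$, and let it claim the cells that it involves. Put $\pi=q\sigma/d\geq\delta$. Lemma~\ref{BiteLemma} gives a source which makes some of these moves and supplies the points of the added edges. Its bounds are $\pi/(4K^2)$ and $2\pi$ on the points of $V_j$, and zero elsewhere. For the first slot we use the trivial source which always supplies $\pi$ times the indicator of the set of colours.

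Each edge is added with $q$-value at most $q/d$, and each block is removed with total $q$-value at most $3q$. We give Lemma~\ref{BiteLemma} the additional tests recording, for $a\in\cB$, the $a$-values of the added edge and of the removed blocks. We also give it the $a$-value of the freed vertices, for $a$ in the system $\cV$ from the previous proof. Let $(M',T')$ be the state after all the moves. Then each vertex gains at most $Cqd$ free neighbours. By transferring, $D\phi(T)$ grows by at most $Cq\|\phi\|_H$, $\phi(T)$ changes by at most $Cq\|\phi\|$, and $\|\phi\|_M$ drops by at most $Cq\|\phi\|_M$, each up to $o(\delta)\|\psi\|_1$. So $(M',T')$ is $(Cq,2\delta)$-good.

Let $\cX$ be the family of chains in which $x_1$ is a colour, $x_j$ is a point in $V_j$ for $j\geq2$, and each $m_j$ is a coloured edge of $M$ inside $V_1$ with colour $u_j$. These blocks are not touched by the moves. Run the sources through Lemma~\ref{ChainLemma}, with $p=\pi$ and $\theta=d^{-(t+1)}\pi^{-(K-1)}$. Let $\cX_u$ consist of the chains in $\cX$ with $x_1=u$ whose other slots lie in the supplied sets. Then (A1) holds.

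By the first property of the labels, each colour is the first slot of $\Omega(d^{t+1})$ chains in $\cX$. So Lemma~\ref{ChainLemma}(ii) gives $\theta|\cX_u|=\Omega(1)$. Pinning $x_1=u$ together with another slot or a block, parts (ii) and (iii) give $a_u(m)=O(\ell^Kd^{-\eta})$. Pinning just another slot or a block, they show that $\theta\pi$ times the number of chains in $\bigcup_u\cX_u$ which use $m$ is $O(1)$. Hence $\sum_ua_u(m)=O(1/\pi)$.
\end{proof}

We now have everything needed for the main theorem. We begin with a state consisting only of dummies, and apply Proposition~\ref{StepProposition} about $\log d$ times, pausing once to plant the absorber.

\begin{proof}[Proof of Theorem~\ref{MainTheorem}]
We may assume that $\epsilon\leq1/2$. Let $\eta=\epsilon/3$, $\sigma=\lceil\Delta^\epsilon\rceil$ and $d=\Delta+\sigma$, so that $d^{2\eta}\leq\sigma\leq2\sqrt d$. Delete edges until each colour has exactly $d$, and take $H$ from Lemma~\ref{RegularLemma}. We must cover all the colours of $H$ by a matching. Let $q$ be a positive constant which is sufficiently small in terms of $\eta$, $\gamma$ and $p_0$.

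Partition $V$ into dummies, and let $T=\emptyset$. This state is $(p_0,\delta)$-good. Apply Proposition~\ref{StepProposition} $\lceil\log d/(cp_0)\rceil$ times with $p=p_0$ and $\omega=\delta$. This is allowed because a $((1-c)p_0,\delta)$-good state is $(p_0,\delta)$-good. By (P3), each vertex now has $O(\delta d\log d)$ neighbours in dummies. Continue to apply the proposition, multiplying $p$ by $1-c$ each time, until the state is $(q,\delta)$-good.

In all these applications we use, for each colour $u$, the test which indicates the spare edges whose point is in $N(u)$. There are $2d\sigma$ such edges. By (P2), at most $O(\sigma\log d)=o(d)$ neighbours of $u$ now lie in spare edges of $M$. At most $qd$ are free, and $o(d)$ lie in dummies. So we can apply Lemma~\ref{AbsorberLemma}, to obtain a $(Cq,2\delta)$-good state and the families $\cX_u$.

Now apply Proposition~\ref{StepProposition} with $\omega=2\delta$, starting from $p=Cq\leq p_0$ and multiplying $p$ by $1-c$ each time, until $p<\delta$. Here we use the tests $d^{\eta/2}a_u$, which are zero on blocks that the chains do not use. The values of $p$ add up to $O(q)$, and each $a_u$ has total $2t+2$. By (P1), the blocks which are removed during these steps have total $a_u$-value $O(q)+o(1)\leq1/2$. So at least half of the chains in each $\cX_u$ \emph{survive}, meaning that all the edges they use remain in the final state $(M^*,T^*)$.

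Let $Y$ be the set of colours which are not in an edge of $M^*$. These are free or lie in dummies, so by (G1) and (P3) each vertex has $O(\delta d\log d)$ neighbours in $Y$. For each $y\in Y$, independently, make the following random choice. Pick a uniformly random edge $e$ through $y$. For each of the two points of $e$ which lies in a coloured edge of $M^*$, with colour $u$ say, pick a uniformly random surviving chain from $\cX_u$. This choice \emph{occupies} the two cells containing the points of $e$, and the edges used by the chains. By (A2), these $O(1)$ cells are distinct with probability $1-o(1)$. We condition on this, which at most doubles each probability.

Summed over $y\in Y$, the probability that $e$ contains a given point is $O(\delta\log d)$. So the same bound holds for the total probability of picking a chain from a given $\cX_u$. By (A2), any cell is therefore occupied with total probability
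$$O(\delta\log d)\cdot O(d/(q\sigma))=O(q^{-1}d^{-\eta}\log d)=o(1).$$
Define a bad event for each pair of possible choices, for two different members of $Y$, which occupy a common cell. The bad events involving any one $y$ have total probability $o(1)$. The Local Lemma, with $x_A=2\mathbb P(A)$, gives choices which occupy disjoint sets of cells.

Delete from $M^*$ all the dummies and all the occupied edges. Add the chosen edges $e$, and the edges $e_1,\dots,e_{t+1}$ of the chosen chains. The result is a matching. It covers $Y$. It also covers the colour of each deleted coloured edge, either as the slot $x_1$ of a chain or as one of its vertices $u_j$. So it covers every colour.
\end{proof}

\section{A lower bound for multigraphs}\label{SectionCube}
In this section we prove Theorem~\ref{CubeTheorem}. The examples are disjoint unions of hypercubes with multiple edges. They rely on the fact that, for $r\geq2$, a perfect matching of the $r$-dimensional cube has an even number of edges in each direction. To see this, note that a facet has an even number of vertices, and that those which are not matched inside it are matched in the perpendicular direction. We create many parity conditions of this kind, in such a way that a few imperfectly matched cubes cannot repair them all.

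\begin{proof}[Proof of Theorem~\ref{CubeTheorem}]
Let $k\geq4$, and call the $k$-element subsets of $[2k]$ \emph{types}. Each $i\in[2k]$ lies in $r=\binom{2k-1}{k-1}$ types, one from each complementary pair. Let $E=k2^{r-1}$, and choose $\Delta\in\{E-\lfloor k/2\rfloor,\,E-\lfloor k/2\rfloor+1\}$ with $\Delta\equiv r\pmod2$. Write $\Delta$ as a sum of $r$ positive odd numbers, and assign one of them to each complementary pair of types. For each type $A$, create $n_A$ colours, where $n_A$ is the number assigned to its pair. There are $2\Delta$ colours altogether.

For each $i\in[2k]$, take an $r$-dimensional cube whose directions are indexed by the types containing $i$. Replace each edge in direction $A$ by $n_A$ parallel edges, one for each colour of type $A$. The union of these $2k$ cubes is a properly coloured $\Delta$-regular bipartite multigraph on $4E$ vertices. Each colour appears in $k$ cubes, and so has $E$ edges.

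Suppose that there is a full rainbow matching, and let $I$ be the set of $i$ for which it does not cover the $i$th cube. For each type $A$, the matching has an odd number $n_A$ of edges in direction $A$. Therefore $I$ meets $A$. A set which meets every $k$-element subset of $[2k]$ has at least $k+1$ elements. So the matching has at most $2E-k-1<2\Delta$ edges, which is a contradiction.

Finally, $\Delta\leq E\leq2^{4^k}$, so $k\geq\frac12\log_2\log_2\Delta$. Hence $E\geq\Delta+\lfloor k/2\rfloor-1\geq\Delta+\frac14\log_2\log_2\Delta-2$.
\end{proof}

\section{Concluding remarks}\label{SectionConclusion}
We finish with the two main questions which our results leave open.

\subsection*{Parallel edges}
The graphs in Theorem~\ref{CubeTheorem} have $2\Delta$ colours, and each colour misses half of the vertices. So they do not contradict Conjecture~\ref{ConjAB}. They do show that the conjecture depends on the number of colours being small, and cannot be deduced from a statement about the maximum degree alone, even one with a larger constant in place of $1$.

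We do not know whether Theorem~\ref{MainTheorem} holds for multigraphs. Our proof uses simplicity in an essential way. Claim~\ref{ClaimRound} needs the entries of $B$ to be small, and Lemma~\ref{ChainLemma} needs two vertices to determine an edge. In a multigraph which is a long cycle with large multiplicities, the free vertices of the graph may be too far apart for short chains to bring them together.

\subsection*{The surplus for simple graphs}
Theorem~\ref{MainTheorem} determines the exponent of the surplus, but the $o(1)$ term tends to zero very slowly. The loss comes from the tree in Proposition~\ref{StepProposition}, which has $K^{\Theta(1/\gamma)}$ nodes. A more economical way of producing independent sets of free vertices might give a surplus of $(\log\Delta)^{O(1)}$. We know of no simple graphs which need more than a constant surplus. A proof that a constant is enough would show that every Latin square of order $n$ has a partial transversal of size $n-O(1)$, and so it would probably need ideas like those in \cite{Montgomery}.

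\end{document}
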